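\documentclass{article}
\title{Characteristic cycles and finite length for unramified $\mathrm{GL}_2$ and its inner form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{globalthm}{Theorem}[section]
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rk}

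\begin{document}
\maketitle

\begin{abstract}
Let $p\ge5$, let $K/\mathbb Q_p$ be unramified of degree $f$, and let $D$ be a quaternion algebra over $K$, split or not. Consider a subquotient of the reduction mod $p$ of an admissible Banach representation of $D^\times$ with an infinitesimal character. Its characteristic cycle consists of $2^f$ multiplicities, indexed by sequences of signs. We prove, with no genericity assumption, that each multiplicity depends only on the number $k$ of sign changes and is divisible by $2^k$. For $D$ non-split this bounds the length of generic mod $p$ Hecke eigenspaces modulo finite-dimensional representations: in multiplicity one it is at most $2$ for quadratic $K$ and at most $5$ for cubic $K$. The proof turns the Casimir relation into an exact equation on the Fargues--Fontaine curve and studies the monodromy of its solutions.
\end{abstract}

\tableofcontents

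\section{Introduction}
\subsection{Main results}
Let $p\ge 5$ be a prime and $F$ a totally real field in which $p$ is unramified. Choose a quaternion algebra over $F$ split at no more than one infinite place, and a place $v\mid p$. Put $K:=F_v$, $f:=[K:\mathbb Q_p]$ and $q:=p^f$, and let $D$ be the completion of the quaternion algebra at $v$. A Hecke eigenspace in mod $p$ cohomology, with infinite level at $v$, is an admissible smooth representation $\pi$ of $D^\times$ over a finite field $\F$.

When $D$ is split, $\pi$ has finite length under the usual assumptions. See \cite{BHHMS4} for multiplicity one, \cite{Ber} and its companion for arbitrary multiplicity, and also \cite{DLLM}. The proofs in \cite{BHHMS4,Ber} use weight cycling to determine which graded modules can come from a subrepresentation.

When $D$ is not split, all irreducible smooth representations are finite-dimensional, so $\pi$ has infinite length. The meaningful invariant is then $\lg^\infty(\pi)$, the largest number of infinite-dimensional quotients in a chain of subrepresentations. Two theorems of Zhao \cite{Zha1,Zha2} together give $\lg^\infty(\pi)\le r\cdot4^f$ in the generic case, where $r$ is the multiplicity of a weight in the socle. Weight cycling is not available for $D^\times$, and for $f>1$ we know of no earlier restriction on the subquotients of $\pi$ beyond their dimension.

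\begin{theorem}[Theorem \ref{thm:global}]\label{thm:A}
Suppose that $D$ is not split, and let $\pi$ be a generic Hecke eigenspace as in Section \ref{sec:global}, of multiplicity $r$. Then
\[
\lg^\infty(\pi)\le r\cdot\lfloor 2^{f+1}/3\rfloor .
\]
\end{theorem}

This is a consequence of a local structure theorem, which holds for both forms of $\GL_2$ and needs no genericity. The graded module $\gr\pi^\vee$ is supported on a union of $2^f$ affine spaces, one for each choice between two variables $y_{n,+},y_{n,-}$ for every $n$ modulo $f$. We index them by sequences of signs $\eps=(\eps_n)_{n\in\Z}$, with $\eps_{n+f}=\eps_n$ if $D$ is split and $\eps_{n+f}=-\eps_n$ otherwise. Let $m_\eps(\pi)$ be the corresponding multiplicity (\S\ref{sec:iw}), and put
\[
k(\eps):=\#\{0\le n<f\mid \eps_{n+1}\neq\eps_n\}.
\]
This number is even if $D$ is split and odd otherwise.

\begin{theorem}[Theorem \ref{thm:cycle}]\label{thm:B}
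Let $\pi$ be a subquotient of the reduction of an admissible unitary Banach representation of $D^\times$ with central and infinitesimal characters. There are integers $c_k(\pi)\ge0$ such that
\[
m_\eps(\pi)=2^{k(\eps)}\,c_{k(\eps)}(\pi)\qquad\text{for all }\eps .
\]
\end{theorem}

Thus characteristic cycles lie in an explicit sublattice of $\Z^{2^f}$ of rank at most $\lfloor f/2\rfloor+1$. For instance, if $D$ is not split, every infinite-dimensional $\pi$ as in Theorem \ref{thm:B} has total multiplicity at least $4f$. The classes $\{\eps\mid k(\eps)=k\}$ play the role of the components of Laumon's global nilpotent cone \cite{Lau}, with the Fargues--Fontaine curve as base curve and $\cO(f)$ in place of the canonical bundle.

These results fall short of a complete description. For $D$ non-split we expect $\lg^\infty(\pi)$ to be $r$ when the local Galois representation is irreducible, and $rf$ when it is reducible and generic. We do not prove this. For $f=1$ the multiplicities were studied by Hu and Wang \cite{HW2}, and the case $f=r=1$ of Theorem \ref{thm:A} is essentially contained in the decompositions found by Tang \cite{Tan}. Our contribution is mainly to the case $f\ge2$.

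\subsection{Outline of the article}
Sorgdrager \cite{Sor} showed that the symbols of the Casimir operators act nilpotently on $\gr\pi^\vee$. In Section \ref{sec:hitchin} we refine his idea, keeping all the Teichm\"uller coefficients of the Casimir operator and not only the leading ones. Together they amount to a quadratic equation $b\bar b=-p\theta^2a^2$ in a period ring, which we call the Hitchin equation.

In Section \ref{sec:cycles} we regard $\pi^\vee$ as a finite module over the Iwasawa algebra of a ramified torus $T$, following Zhao \cite{Zha2}. The unknown $a$ is a character of $T$. High $p$-th powers of the generators of the Iwasawa algebra almost commute. They therefore have a joint spectrum on the fibre of $\pi^\vee$ at $a$, and this spectrum consists of solutions $b$ of the Hitchin equation. The solutions are listed by factoring $a$.

We then prove that spectral multiplicities stay constant while the factors of $a$ move. Permuting the factors relates different components of $\gr\pi^\vee$. At one particular position of the factors, the component $\eps$ splits into $2^{k(\eps)}$ families of solutions, which gives the divisibility. Products of Lubin--Tate periods, in this position, were introduced into the subject in \cite{BHHMS3}. Section \ref{sec:global} contains the global application.

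\section{Preliminaries}
We fix a finite field $\F\supseteq\F_{q^2}$ and put $W:=W(\F)\supseteq\cO_K$. Let $\eta\in W$ be a root of unity with $\eta^q=-\eta$, so that $\eta^2$ is a non-square in $\cO_K^\times$. Roots of unity in $W$ and their images in $\F$ are denoted by the same letters.

\subsection{Iwasawa algebras and characteristic cycles}\label{sec:iw}
Put $\theta:=1$ if $D$ is split and $\theta:=\eta$ otherwise. Then $D$ is generated over $K$ by elements $\Pi,j$ with
\[
\Pi^2=p,\qquad j^2=\theta^2,\qquad j\Pi=-\Pi j .
\]
They generate an $\cO_K$-order $\cO_D$, which is an Iwahori order or the maximal order. Let $G$ be the group of elements of reduced norm one in $1+\Pi\cO_D$, and $G_n:=G^{p^n}=G\cap(1+p^n\Pi\cO_D)$. Let $H$ be the group of roots of unity in $\cO_K[j]^\times$. Put $\Lambda:=\F[\![G]\!]$, with maximal ideal $\m$.

Choose a $\Z_p$-basis $(\kappa_i^*)$ of $\cO_K$ consisting of roots of unity, and let $(\kappa_i)$ be its dual for the trace form. Put $e_1:=\Pi$, $e_2:=j\Pi$, $e_3:=pj$. The elements $g_{s,i}:=\exp(\kappa_ie_s)$ form an ordered basis of $G$. We use the Artin--Hasse coordinates $X_{s,i}\in\Z_p[\![g_{s,i}-1]\!]$, defined by
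\begin{equation}\label{eq:AH}
\log g_{s,i}=\sum_{r\ge0}p^{-r}X_{s,i}^{p^r}.
\end{equation}
Replacing $g_{s,i}$ by its inverse changes the sign of $X_{s,i}$. For $n\in\Z$ define linear forms over $\F$ by
\[
x_{s,n}:=\sum_i(\kappa_i^*)^{p^{-n}}X_{s,i},\qquad
y_{n,\pm}:=x_{1,n}\pm\theta^{-p^{-n}}x_{2,n}.
\]

For $w\in\{2,\frac{p+1}2\}$, give weight $1$ to $X_{1,i},X_{2,i}$ and weight $w$ to $X_{3,i}$, and filter $\Lambda$ by the weights of ordered monomials.
\begin{itemize}
\item For $w=2$ this is the $\m$-adic filtration. The graded ring is the enveloping algebra of a sum of $f$ Heisenberg algebras, whose centre is spanned by the $x_{3,n}$ (\cite[\S5.3]{BHHMS1}, \cite[\S2]{HW1}).
\item For $w=\frac{p+1}2$ the graded ring is the polynomial ring $\F[X_{s,i}]$. Indeed, give the successive layers of the filtration $G\cap(1+\Pi^i\cO_D)$ the weights $1,w,p,pw,p^2,\dots$. A $p$-th power multiplies the weight by $p$, and the weight of a commutator is strictly larger than the sum of the weights. So the Jennings--Lazard theory of $N_p$-series applies \cite[Ch.~11, \S1]{Pas}. A similar weight is used for $f=1$ in \cite{Tan}.
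\end{itemize}
In both cases the $X_{s,i}^p$ are central in $\gr\Lambda$, and $H$ preserves the filtration. In $\gr\Lambda$, the group $H$ fixes $x_{3,n}$ and acts on $y_{n,\pm}$ by $\alpha^{\pm p^{-n}}$. Here $\alpha$ is a character of order $q-1$ if $D$ is split, and of order $q+1$ otherwise.

Take $w=2$, and let $J\subseteq\gr\Lambda$ be the ideal generated by the $x_{3,n}$ and the $y_{n,+}y_{n,-}$. The ring $\overline R:=\gr\Lambda/J$ is commutative. Its minimal primes are the ideals $\mathfrak p_\eps:=(y_{n,-\eps_n}\mid n\in\Z)$, for sign sequences with $\eps_{n+f}=\theta^{q-1}\eps_n$. If $N=\pi^\vee$ is finitely generated over $\Lambda$ and a power of $J$ kills $\gr N$, put
\[
m_\eps(\pi):=\sum_{i\ge0}\lg\big(J^i\gr N/J^{i+1}\gr N\big)_{\mathfrak p_\eps}.
\]
This does not depend on the good filtration and is additive in exact sequences \cite[\S3]{BHHMS2}.

Finally, put $T:=\exp(\cO_K\Pi)$ and $T_n:=T^{p^n}$. Their Iwasawa algebras are $\Lambda_T=\F[\![X_{1,i}]\!]$ and $\Lambda_{T_n}=\F[\![X_{1,i}^{p^n}]\!]$. We write $S:=\gr\Lambda_T=\F[x_{1,0},\dots,x_{1,f-1}]$.

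\subsection{Period rings}\label{sec:periods}
Let $C\supseteq\F$ be an algebraically closed field, complete for a nontrivial real valuation $v$. Let $B$ be the ring of Fargues and Fontaine attached to $C$, with Frobenius $\varphi$. Put $E:=K(\varpi)$ with $\varpi^2=p$, and $B_E:=B\otimes_KE$. We extend $\varphi^f$ to $B_E$ by $E$-linearity, and write $b\mapsto\bar b$ for the involution $\varpi\mapsto-\varpi$.

For $R>0$ let $\val_R$ be the Gauss valuation on $B_E$ with $\val_R[x]=v(x)$ and $\val_R(p)=R$. It is invariant under the involution, and $R\mapsto\val_R(b)$ is concave. For $x\in\m_C$ put
\[
\ell(x):=\sum_{n\in\Z}[x^{p^n}]p^{-n},\qquad t(x):=\sum_{n\in\Z}[x^{q^n}]\varpi^{-n}.
\]
We use the following results of \cite[Ch.~4 and Thm.~6.2.1]{FF}.
\begin{enumerate}[(a)]
\item The maps $\ell\colon\m_C\to B^{\varphi=p}$ and $t\colon\m_C\to B_E^{\varphi^f=\varpi}$ are bijective. They identify their targets with the universal covers of the multiplicative group and of a Lubin--Tate group. In particular $E\cdot t(x)\subseteq t(\F[\![x^{1/p^\infty}]\!])$.
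\item The graded ring $\bigoplus_{n\ge0}B_E^{\varphi^f=\varpi^n}$ is a domain with degree zero part $E$. A nonzero homogeneous element of positive degree is a product of elements of degree one, uniquely up to order and $E^\times$.
\end{enumerate}

Let $A:=\F[X_{s,i}^{1/p^\infty}]$, where the variables now commute. A \emph{point} is an $\F$-algebra map $\xi\colon A\to C$ with $\xi(X_{s,i})\in\m_C$. We attach to it
\[
L_s(\xi):=\sum_i\kappa_i^*\,\ell(\xi(X_{s,i})),\qquad a(\xi):=L_1(\xi),\qquad b(\xi):=L_3(\xi)+\varpi L_2(\xi).
\]
Galois descent gives $K\otimes_{\mathbb Q_p}B^{\varphi=p}=B^{\varphi^f=q}$. So points correspond bijectively to pairs $(a,b)\in B^{\varphi^f=q}\times B_E^{\varphi^f=q}$. The \emph{Hitchin equation} is
\begin{equation}\label{eq:hitchin}
b\,\bar b=-p\,\theta^2a^2 .
\end{equation}

\begin{lemma}\label{lem:leading}
Let $\xi$ be a point, let $s\in\{1,2,3\}$, and put $\sigma_s:=\min_iv(\xi(X_{s,i}))$.
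\begin{enumerate}[(i)]
\item If $0<\sigma\le\sigma_s$ and $(p^n-p^{n-1})\sigma<R<(p^{n+1}-p^n)\sigma$, then
\[
\val_R\big(L_s(\xi)-[\xi(x_{s,n})^{p^n}]p^{-n}\big)>p^n\sigma-nR .
\]
\item There is $0\le n<f$ such that $\val_R L_s(\xi)\le p^n\sigma_s-nR$ for all $R>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $R$ as in (i), the function $m\mapsto p^m\sigma-mR$ on $\Z$ has a strict minimum at $m=n$. Part (i) follows, since $\val_R([x]+[y]-[x+y])\ge R+\min(v(x),v(y))$. For (ii) we may assume $\sigma_s<\infty$. Choose $n$ with $v(\xi(x_{s,n}))=\sigma_s$. By (i) the inequality is an equality on an interval, so it holds everywhere by concavity.
\end{proof}

\subsection{The main hypothesis}\label{sec:hyp}
Let $\cO$ be the ring of integers of a finite extension of $\mathbb Q_p$ with residue field $\F$. We consider smooth representations $\pi$ of $D^\times$ over $\F$ satisfying the following condition.
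\begin{enumerate}
\item[(H)] There is an admissible Banach representation $V$ of $D^\times$ over $\cO[1/p]$, with a central character and an invariant unit ball $V^0$, such that the locally $\mathbb Q_p$-analytic vectors of $V$ have an infinitesimal character and $\pi$ is a subquotient of $V^0\otimes_\cO\F$.
\end{enumerate}
This condition passes to subquotients. Throughout Sections \ref{sec:hitchin} and \ref{sec:cycles} we assume (H) and put $M:=\Hom_\cO(V^0,\cO)$ and $N:=\pi^\vee$. Then $M$ is a finitely generated $W[\![G]\!]$-module without $p$-torsion, and $N$ is a subquotient of $M/pM$.

\section{The Hitchin equation}\label{sec:hitchin}
In this section we prove Theorem \ref{thm:hitchin}, which extracts infinitely many relations on $N$ from the infinitesimal character.

\subsection{Asymptotic operators}
Let $I$ be the augmentation ideal of $W[\![G]\!]$. For real $s$ we write $I^s$ for $I^{\max(0,\lceil s\rceil)}$. The filtration $\sum_ip^iI^{s-2i}$ is, up to scaling, Lazard's filtration for the standard $p$-valuation of $G$ \cite{Laz}. Its graded ring is noetherian, so the Artin--Rees property gives a constant $c_0\ge2$ such that, for $m\in M$,
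\begin{equation}\label{eq:AR}
pm\in I^sM\ \Longrightarrow\ m\in\sum_{i\ge0}p^iI^{s-c_0-2i}M .
\end{equation}

Let $\widetilde A:=W[X_{s,i}^{1/p^\infty}]$, with the Frobenius lift $\varphi(X_{s,i})=X_{s,i}^p$. Then $\widetilde A/p^k=W_k(A)$. For $x\in W_k(A)$ and $n\gg0$, the element $\varphi^n(x)$ is a polynomial. Reading its monomials as ordered monomials, we obtain an element
\[
x^{(n)}\in W[\![G]\!]/p^k .
\]
For $k=1$ this attaches elements $x^{(n)}\in\Lambda$ to each $x\in A$.

\begin{lemma}\label{lem:commute}
Let $x,y\in W_k(A)$ and $c>0$. For $n\gg0$ we have $x^{(n)}y^{(n)}\equiv(xy)^{(n)}$ modulo $I^{cp^n}$, and $x^{(n)}$ commutes with $G_n$ modulo $I^{cp^n}$.
\end{lemma}
\begin{proof}
Modulo $p$ we have $X_{s,i}^{p^m}\in\F[\![G_m]\!]$. Hence modulo $p^k$ we have $X_{s,i}^{p^{m+k}}\in W[\![G_m]\!]$. So all the monomials involved lie in $W[\![G_m]\!]/p^k$, with $n-m$ bounded. The group $G_m/G_{2m}$ is abelian, and $g-1\in I^{p^{2m-k}}+(p^k)$ for $g\in G_{2m}$.
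\end{proof}

For $x\in W_k(A)$, let $\nu_k(x)$ be the supremum of the $c\ge0$ such that, for $n\gg0$,
\[
x^{(n)}I^sM\subseteq I^{s+cp^n}M+p^kM\qquad\text{for all integers }s\ge0 .
\]
We have $\nu_k(x+y)\ge\min(\nu_k(x),\nu_k(y))$ and $\nu_k(\varphi x)=p\,\nu_k(x)$.

\begin{lemma}\label{lem:teich}
If $x=\sum_{i<k}p^i[x_i]\in W_k(A)$, then $\nu_1(x_i)\ge\nu_k(x)$ for all $i<k$.
\end{lemma}
\begin{proof}
We first show that $\nu_k([y])\ge\nu_1(y)$ for $y\in A$. Let $r\ge k$, and let $y_r\in W_k(A)$ lift $y^{1/p^r}$, so that $[y]=y_r^{p^r}$. Let $0\le c<p^{-r}\nu_1(y)$. By \eqref{eq:AR}, for $n\gg0$ and modulo $p^kM$,
\[
y_r^{(n)}\,p^iI^sM\subseteq p^iI^{s+cp^n}M+p^{i+1}I^{s-c_0-2k}M .
\]
Apply this $p^r$ times. The second term can be used fewer than $k$ times, so Lemma \ref{lem:commute} gives $\nu_k([y])\ge(p^r-k)c$. Letting $r$ grow proves the claim.

Clearly $\nu_1(x_0)\ge\nu_k(x)$. Write $x-[x_0]=px'$. The claim gives $\nu_k(px')\ge\nu_k(x)$, and then \eqref{eq:AR} gives $\nu_{k-1}(x')\ge\nu_k(x)$. We conclude by induction on $k$.
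\end{proof}

\subsection{The Casimir relation}
Define elements of $W(A)$ by
\[
L_s^\flat:=\sum_i\kappa_i^*\sum_{r\ge0}p^rX_{s,i}^{1/p^r},\qquad
z:=(L_3^\flat)^2-p(L_2^\flat)^2+p\theta^2(L_1^\flat)^2=\sum_{i\ge0}p^i[\zeta_i],
\]
where the last equality defines $\zeta_i\in A$. The weights of the $\zeta_i$ tend to $0$. The content of the next theorem is that its bound does not depend on $i$.

\begin{theorem}\label{thm:hitchin}
For every $i\ge0$ we have $\zeta_i^{(n)}N\subseteq\m^{p^n}N$ for $n\gg0$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:teich} and the Artin--Rees property in $\Lambda$, it suffices to show that $\nu_k(z)\ge p-2$ for all $k$.

\paragraph{Step 1.} For $R\ge c_0$ and $m\in M$ put $\ord_R(m):=\sup\{s\mid m\in\sum_ip^iI^{s-iR}M\}$. We claim that $\ord_R(pm)=R+\ord_R(m)$. The inequality $\ge$ is clear. Conversely, suppose that $pm=m_0+pm_1$ with $m_0\in I^sM$ and $\ord_R(m_1)\ge s-R$. Then \eqref{eq:AR} gives $\ord_R(m-m_1)\ge s-c_0\ge s-R$, which proves the claim.

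So $\ord_R$ extends to a valuation on $M[1/p]$. Let $M_R$ be the completion. Each $X_{s,i}$ raises $\ord_R$ by at least $1$, so the series \eqref{eq:AH} converges to an operator on $M_R$. A continuous $\cO$-linear form on $M_R$ maps $I^sM$ into elements of valuation at least $s/R-O(1)$. It is therefore a vector of $V$, and this vector is locally analytic by Amice's criterion. These forms separate the points of $M_R$. Hence the centre of the enveloping algebra of $\operatorname{Lie}G$ acts on $M_R$ by scalars.

\paragraph{Step 2.} The elements $e_1,e_2,e_3$ anticommute and have squares $p$, $-p\theta^2$, $p^2\theta^2$. Put $\partial_s:=\sum_i\varphi^n(\kappa_i^*)\log g_{s,i}$. Then
\[
\Delta_n:=\partial_3^2-p\,\partial_2^2+p\,\varphi^n(\theta^2)\,\partial_1^2
\]
is a multiple of the Casimir operator of the embedding $\varphi^n$ of $K$. So it acts on $M_R$ by a scalar, which depends only on $n$ modulo $f$.

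Take $R=p^n/k$ with $n$ large. In
\[
p^n\log g_{s,i}=\sum_{r\le n}p^{n-r}X_{s,i}^{p^r}+\sum_{r>n}p^{n-r}X_{s,i}^{p^r},
\]
the first sum is integral, and the second raises $\ord_R$ by at least $(p-1)p^n$. Let $z_n\in W[\![G]\!]$ be obtained from $p^{2n}\Delta_n$ by dropping the second sums. Then $z_n\equiv z^{(n)}\bmod p^k$.

The scalar $p^{2n}\Delta_n$ raises $\ord_R$ by at least $(2n-O(1))R$, which exceeds $(p-1)p^n$ for $n\gg0$. Hence $z_n$ raises $\ord_R$ by at least $(p-1)p^n$. Since $kR=p^n$, we obtain $z_nI^sM\subseteq I^{s+(p-2)p^n}M+p^kM$.
\end{proof}

For $w=2$, the following consequence is due to Sorgdrager \cite{Sor} and Zhao \cite{Zha2}.

\begin{corollary}\label{cor:finite}
Let $w\in\{2,\frac{p+1}2\}$ and give $N$ a good filtration for this weight. Then the $y_{n,+}y_{n,-}$ act nilpotently on $\gr N$, and $\gr N$ is finitely generated over $S$. If $w=2$, a power of $J$ kills $\gr N$.
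\end{corollary}
\begin{proof}
Expand $z$ as a sum of monomials times powers of $p$. The least weight of a monomial accompanying $p^{2r}$ is $2wp^{-r}$, and for $p^{2r+1}$ it is $2p^{-r}$. These weights decrease strictly with the power of $p$. Carries in Witt vector addition do not lower weights, so they do not affect initial forms. Putting $n=-r$, the initial form of $\zeta_{2r+1}$ is therefore $\theta^2(y_{n,+}y_{n,-})^{p^n}$. That of $\zeta_{2r}$ is $x_{3,n}^{2p^n}$ plus a polynomial in the $X_{1,i}^{p^n},X_{2,i}^{p^n}$, and this polynomial is absent if $w=2$.

For $r\ge2$ these forms have weight less than $1/2$. By Theorem \ref{thm:hitchin}, their $p^m$-th powers kill a finite set of generators of $\gr N$ for $m\gg0$. These powers are central, so they kill $\gr N$. All the assertions follow.
\end{proof}

In particular $N$ is finite over $\Lambda_T$, and its $\m$-adic filtration is good over $\Lambda_T$. If $\m_{T_n}$ is the maximal ideal of $\Lambda_{T_n}$, we deduce that for every integer $c>f$ and $n\gg0$
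\begin{equation}\label{eq:depth}
\m^{cp^n}N\subseteq\m_{T_n}^{\,c-f-1}N .
\end{equation}

\section{Characteristic cycles and finite length}\label{sec:cycles}
In this section we prove Theorem \ref{thm:cycle} and deduce a bound for $\lg^\infty$ in Corollary \ref{cor:length}.

\subsection{Solutions of the Hitchin equation}
Let $\cR:=\F[\![u_0^{1/p^\infty},\dots,u_{f-1}^{1/p^\infty}]\!]$. For $\tau\in\mathbb R_{>0}^f$ let $v_\tau$ be the monomial valuation with $v_\tau(u_i)=\tau_i$. Take for $C$ any algebraically closed complete extension of $(\Frac\cR,v_\tau)$. Put $t_i:=t(u_i)$ and $t_i':=t(\eta u_i)$. From the definition of $t$,
\begin{equation}\label{eq:bar}
\overline{t_i}=\eta^{-1}t_i',\qquad\overline{t_i'}=\eta\,t_i .
\end{equation}
For $\delta\in\{0,1,-1\}^f$ define
\[
a:=\prod_it_it_i',\qquad b_\delta:=\prod_it_i^{1+\delta_i}(t_i')^{1-\delta_i},\qquad e(\delta):=\sum_i\delta_i,\qquad k(\delta):=\#\{i\mid\delta_i\ne0\}.
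\]
We call $\delta$ \emph{allowed} if $\theta\eta^{e(\delta)}\in K$. This means that $k(\delta)$ is even if $D$ is split, and odd otherwise.

Let $\cN$ be the set of points with first coordinate $a$ which satisfy \eqref{eq:hitchin}. Let $E^1$ be the group of elements of norm one in $1+\varpi\cO_E$. For allowed $\delta$ put
\[
U(\delta,\pm):=\{(a,\,\pm\varpi\theta\eta^{e(\delta)}\gamma\,b_\delta)\mid\gamma\in E^1\}.
\]

\begin{proposition}\label{prop:solutions}
The set $\cN$ is the disjoint union of the $U(\delta,\pm)$. Its points take values in $\cR$ and do not depend on $\tau$ or $C$. Each $U(\delta,\pm)$ is a compact subset of $\cR^{3f}$.
\end{proposition}
\begin{proof}
No two of the $2f$ elements $t_i,t_i'$ are proportional over $E$. For different indices this follows from \S\ref{sec:periods}(a). If $t_i'=ct_i$, then \eqref{eq:bar} gives $c\bar c=\eta^2$, and $\eta^2$ is not a norm from $E$.

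By unique factorisation and \eqref{eq:bar}, a solution of \eqref{eq:hitchin} has the form $b=c\,b_\delta$ for unique $\delta$ and $c\in E^\times$. We have $b_\delta\overline{b_\delta}=\eta^{-2e(\delta)}a^2$, so the equation becomes $c\bar c=-p(\theta\eta^{e(\delta)})^2$. Now $-p=\varpi\bar\varpi$, a unit of $K$ is a norm exactly when it is a square, and the norm one group is $\{\pm1\}\times E^1$. This proves the first assertion.

The series $t_i,t_i'$ converge in $B^+_{\mathrm{cris}}(\cR/(u_0,\dots,u_{f-1}))\otimes_KE$. Apply \cite[Thm.~A]{SW} to $\Hom(\mathbb Q_p/\Z_p,\mu_{p^\infty})$. It shows that $\ell$ identifies the topologically nilpotent elements of $\cR$ with the $\varphi=p$ eigenspace of this crystalline ring, compatibly with $\cR\to\cO_C$. This gives the second assertion. Finally, $E^1$ acts on the coordinates through matrices over $\Z_p$, for the group law of the universal cover, so it acts continuously.
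\end{proof}

We attach to $U(\delta,\pm)$ the sign sequence $\eps$ given by
\begin{equation}\label{eq:signs}
\eps_n=\pm(-1)^{\#\{i<n\mid\delta_i\ne0\}}\qquad(0\le n\le f).
\end{equation}
Then $k(\eps)=k(\delta)$, and each $\eps$ is attached to exactly $2^{k(\eps)}$ of these sets. We write $U_\eps$ for their union.

For $0\le n\le f$ let $a_n$ be the monomial $\prod_{i<n}(\eta u_i^2)^q\prod_{i\ge n}(\eta u_i^2)$.

\begin{lemma}\label{lem:gauss}
Take $\tau=(1,p,\dots,p^{f-1})$, and put $\sigma:=2(q-1)/(p-1)$.
\begin{enumerate}[(i)]
\item Let $\xi\in U(\delta,\pm)$ and $0\le n<f$. Then
\[
\xi(x_{1,n})^{p^n}\equiv a_n,\qquad
\xi(x_{2,n})^{p^n}\equiv\eps_n\theta a_n,\qquad
\xi(x_{3,n})^{p^n}\equiv2\delta_n\eps_n\theta a_nu_n^{q-1}.
\]
The first two congruences are modulo elements of valuation $>v(a_n)=p^n\sigma$. The third is modulo elements of valuation $>v(a_nu_n^{q-1})=\frac{p+1}2p^n\sigma$.
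\item The map $\Lambda_T\to\cR$, $X_{1,i}\mapsto\xi(X_{1,i})$, which depends only on $a$, is injective. It pulls $v$ back to $\sigma$ times the order of vanishing.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $R_n:=2(q-1)p^n=(p^{n+1}-p^n)\sigma$. For $R_{n-1}<R<R_n$, each of $t_i,t_i'$ has a single dominant term for $\val_R$. It is the term of index $1$ if $i<n$, and of index $0$ otherwise. So the dominant terms of $a$ and $b(\xi)$ are $[a_n]p^{-n}$ and $\eps_n\varpi\theta[a_n]p^{-n}$.

At $R=R_n$, the terms of index $0$ and $1$ of $t_n$ have the same valuation, and likewise for $t_n'$. With $\lambda:=[u_n^{q-1}]\varpi^{-1}$, the dominant part of $b(\xi)$ is then
\[
\eps_n\varpi\theta[a_n]p^{-n}(1+\lambda)^{1+\delta_n}(1-\lambda)^{1-\delta_n}.
\]
The term linear in $\lambda$ belongs to $L_3(\xi)$, and the others to $\varpi L_2(\xi)$.

Evaluating Lemma \ref{lem:leading}(ii) at $R=R_n$ now gives $\sigma_1,\sigma_2\ge\sigma$ and $\sigma_3\ge\frac{p+1}2\sigma$. Part (i) follows from Lemma \ref{lem:leading}(i), used with $R_{n-1}<R<R_n$ for $s=1,2$ and with $R=R_n$ for $s=3$. Part (ii) follows from (i), because the monomials $a_0,\dots,a_{f-1}$ are algebraically independent.
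\end{proof}

From now on we regard $\Lambda_T$ as a subring of $\cR$.

\subsection{Spectral multiplicities}
If $N$ is torsion over $\Lambda_T$, then all the $m_\eps(\pi)$ vanish. We assume that this is not the case. Fix $\tau$ and $C$ as above, and put
\[
N_n:=N\otimes_{\Lambda_{T_n}}C .
\]
This is a finite-dimensional vector space. We give it the norm whose unit ball is the $\cO_C$-span of $N\otimes1$. A sequence of real numbers $c_n\ge0$ is \emph{negligible} if $c_n^{1/p^n}\to0$.

\begin{lemma}\label{lem:represent}
For $x\in A$ there are endomorphisms $[x]_n$ of $N_n$, for $n\gg0$, such that
\[
\sup_{m\in N}\big\|[x]_n(m\otimes1)-(x^{(n)}m)\otimes1\big\|
\]
is negligible. They are unique up to negligible error. Up to negligible error, $x\mapsto[x]_n$ is a ring homomorphism.
\end{lemma}
\begin{proof}
Choose a free $\Lambda_T$-submodule $N^0\subseteq N$ and a nonzero $\beta\in\Lambda_T$ with $\beta N\subseteq N^0$. Let $(m_l)$ be a basis of $N^0$ over $\Lambda_{T_n}$, and define $[x]_n(m_l\otimes1):=(x^{(n)}m_l)\otimes1$.

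For $m\in N$ write $\beta^{p^n}m=\sum\lambda_lm_l$ with $\lambda_l\in\Lambda_{T_n}$. By Lemma \ref{lem:commute}, $\beta^{p^n}x^{(n)}m\equiv\sum\lambda_lx^{(n)}m_l$ modulo $\m^{cp^n}N$, for any $c$ and $n\gg0$. By \eqref{eq:depth} this gives the required estimate. Uniqueness holds because $N\otimes1$ spans the unit ball. For the same reason $\|[x]_n\|\le1$ for $n\gg0$, and the last assertion follows from Lemma \ref{lem:commute}.
\end{proof}

The matrix of the endomorphism just constructed has entries in $\beta^{-p^n}\Lambda_{T_n}$ and does not depend on $\tau$.

For $P=\sum c_l\otimes x_l\in C\otimes_\F A$ put
\[
[P]_n:=\sum c_l^{p^n}[x_l]_n,\qquad\|P\|:=\limsup_n\|[P]_n\|^{1/p^n}.
\]
This is a submultiplicative ultrametric seminorm on the commutative $C$-algebra $C\otimes_\F A$.

\begin{proposition}\label{prop:radius}
If $|\xi(P)|<1$ for all $\xi\in\cN$, then $\|P^m\|\to0$ as $m\to\infty$.
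\end{proposition}
\begin{proof}
The spectral radius of $P$ is attained by a bounded multiplicative seminorm \cite[Thm.~1.3.1]{Berk}. Such a seminorm comes from a $C$-algebra map $\xi$ to an algebraically closed complete extension of $C$, with $|\xi(\cdot)|\le\|\cdot\|$. By Proposition \ref{prop:solutions}, it suffices to show that $\xi$ is a point with first coordinate $a$ which satisfies \eqref{eq:hitchin}.

The endomorphism $[X_{1,i}]_n$ is the scalar $X_{1,i}^{p^n}\in\cR$. So $\xi$ agrees on the $X_{1,i}$ with the embedding $\Lambda_T\subseteq\cR$.

Put $\gamma:=\max_i|\xi(X_{1,i})|<1$. Suppose that $x\in A$ satisfies $x^{(n)}N\subseteq\m^{p^n}N$ for $n\gg0$. Since $(x^{p^r})^{(n)}=x^{(n+r)}$, the inclusion \eqref{eq:depth} gives $\|x^{p^r}\|\le\gamma^{p^r-f-1}$ for all large $r$. Hence $|\xi(x)|\le\gamma$. This applies to the $X_{s,i}$, so $\xi$ is a point. By Theorem \ref{thm:hitchin} it also applies to every $\zeta_i$.

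So all the Teichm\"uller coefficients of $\xi(z)$ have absolute value at most $\gamma$. It follows that $p^{-2n}\varphi^n(\xi(z))\to0$ in $B$. On the other hand $p^{-n}\varphi^n(\xi(L_s^\flat))\to L_s(\xi)$. We obtain $L_3(\xi)^2-pL_2(\xi)^2+p\theta^2L_1(\xi)^2=0$, which is \eqref{eq:hitchin}.
\end{proof}

Let $U\subseteq\cN$ be open and closed. We say that $P$ is \emph{adapted to $U$} if $|\xi(P)-1_U(\xi)|<1$ for all $\xi\in\cN$. By the non-archimedean Stone--Weierstrass theorem \cite{Kap}, there is such a $P$ in $\Frac(\cR)\otimes_\F A$. Let $\mu_n(U)$ be the number of eigenvalues $\lambda$ of $[P]_n$ with $|\lambda-1|<1$, counted with multiplicity. We write $\mu(U)$ for the sequence $(\mu_n(U))_n$, taken up to changing finitely many terms.

\begin{lemma}\label{lem:measure}
The sequence $\mu(U)$ does not depend on any choice, and is additive in $U$.
\end{lemma}
\begin{proof}
Proposition \ref{prop:radius} applies to $P^2-P$ and $P^p-P$. So, for $j$ large and then $n\gg0$, the operator $Y=[P]_n^{p^j}$ satisfies $\|Y^2-Y\|<1$ and $\|Y^p-Y\|<1$. The powers $Y^{p^i}$ then converge to an idempotent $E_n(P)$ of rank $\mu_n(U)$, and $\|E_n(P)-Y\|\le\|Y^p-Y\|$. Thus
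\begin{equation}\label{eq:approx}
\lim_{j\to\infty}\ \limsup_n\big\|E_n(P)-[P^{p^j}]_n\big\|^{1/p^n}=0 .
\end{equation}
Moreover $\|P^{p^j}\|$ is bounded, since $(P^{p^j})_j$ is a Cauchy sequence.

Let $\cN=\bigsqcup U_l$ be a finite partition into open and closed sets, with adapted elements $P_l$. Apply Proposition \ref{prop:radius} to $1-\sum P_l$ and to $P_lP_{l'}$ for $l\ne l'$. With \eqref{eq:approx} this gives, for $n\gg0$,
\[
\Big\|1-\sum_lE_n(P_l)\Big\|<1,\qquad\|E_n(P_l)E_n(P_{l'})\|<1 .
\]
By the first inequality, the images of the $E_n(P_l)$ span $N_n$. By the second they are independent: given a relation, apply the idempotent attached to a term of largest norm. Hence $\sum_l\rk E_n(P_l)=\dim N_n$. This holds for every partition and all choices, which proves both assertions.
\end{proof}

\begin{proposition}\label{prop:constant}
The sequence $\mu(U)$ does not depend on $\tau$.
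\end{proposition}
\begin{proof}
Since $\mathbb R_{>0}^f$ is connected, it suffices to show that $\mu(U)$ is constant near a given $\tau^0$. Choose $P\in\Frac(\cR)\otimes A$ adapted to $U$ for $\tau^0$. There is a nonzero $d\in\cR$ such that $dP\in\cR\otimes A$ and the matrices $d^{p^n}[P]_n$ have entries in $\cR$.

Given $c>0$, for $\tau$ close to $\tau^0$ we have
\begin{equation}\label{eq:close}
(1-c)\,v_{\tau^0}\le v_\tau\le(1+c)\,v_{\tau^0}\qquad\text{on }\cR .
\end{equation}
By compactness, $v_{\tau^0}(\xi(P)-1_U(\xi))$ has a positive lower bound on $\cN$. So $P$ remains adapted to $U$ for $\tau$ near $\tau^0$.

By Proposition \ref{prop:radius} we can fix $j$ and $n_0$ such that, for $n\ge n_0$, the entries of $([P]_n^2-[P]_n)^{p^j}$ satisfy $v_{\tau^0}\ge p^n$. (The operator norm and the norm of the matrix differ by a factor at most $|\beta|^{-p^n}$.) These entries lie in $d^{-2p^{j+n}}\cR$. By \eqref{eq:close} they satisfy $v_\tau>0$ on a ball around $\tau^0$ which does not depend on $n$.

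Fix $n\ge n_0$. For each $\tau$ in this ball, the characteristic polynomial of $[P]_n$, which lies in $\Frac(\cR)[t]$, is congruent for $v_\tau$ to exactly one polynomial of the form $t^{l}(t-1)^{l'}$. Each such congruence is an open condition on $\tau$. So $l'=\mu_n(U)$ is constant on the ball.
\end{proof}

\begin{corollary}\label{cor:monodromy}
If $k(\delta)<f$, then $\mu(U(\delta,\pm))$ depends only on $k(\delta)$. If $k(\delta)=f$, it depends only on $\prod_i\delta_i$.
\end{corollary}
\begin{proof}
The element $\Pi$ acts on $N$ and commutes with $T$. Conjugation by $\Pi$ changes the signs of the $X_{2,i}$ and $X_{3,i}$. Hence $\mu(U(\delta,+))=\mu(U(\delta,-))$.

Consider the automorphisms of $\cR$ which permute the $u_i$, and those of the form $(u_i,u_l)\mapsto(\eta u_i,\eta^{-1}u_l)$ with $i\ne l$. They fix $a$, because $t(\eta^2u)=\eta^2t(u)$. So they fix $\Lambda_T$ pointwise. They also permute the valuations $v_\tau$. By Proposition \ref{prop:constant} they preserve $\mu$. The former permute the entries of $\delta$, and the latter negate the two entries $\delta_i,\delta_l$. If some entry of $\delta$ is zero, we can therefore negate any single entry.
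\end{proof}

\subsection{Characteristic cycles}
We now take $\tau=(1,p,\dots,p^{f-1})$. Let $w\in\{2,\frac{p+1}2\}$, and give $N$ the good filtration generated by $N$ in degree $0$. It is stable under $H$. Put
\[
\overline N:=\Frac(S)\otimes_S\gr N .
\]
By Corollary \ref{cor:finite}, this space has finite dimension over $\Frac S$.

Consider a fraction $P=x/s$, where $x\in\F[X_{s',i}]$ and $0\ne s\in S$ are homogeneous of the same weight. We view $s$ as a scalar in $\cR$, so that $P\in\Frac(\cR)\otimes A$. The element $P^p$ also acts on $\overline N$, since the $p$-th powers of the variables are central in $\gr\Lambda$.

\begin{lemma}\label{lem:compare}
If such a $P$ is adapted to $U$, then for $n\gg0$ the integer $\mu_n(U)$ is $q^n$ times the dimension of the generalised $1$-eigenspace of $P^p$ on $\overline N$.
\end{lemma}
\begin{proof}
In the proof of Lemma \ref{lem:represent}, take $N^0$ to be spanned by elements whose symbols form a basis of $\overline N$. Take for the $m_l$ their products with the monomials in the $X_{1,i}$ whose exponents are less than $p^n$. The symbols of the $m_l$ form a basis of $\overline N$ over $\Frac(\gr\Lambda_{T_n})$, a subfield of index $q^n$ in $\Frac S$.

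Write $\beta^{p^n}x^{(n)}m_l=\sum_{l'}\lambda_{ll'}m_{l'}$ with $\lambda_{ll'}\in\Lambda_{T_n}$. The symbols are independent, so
\[
\deg\lambda_{ll'}+\deg m_{l'}\ge p^n(\deg\beta+\deg x)+\deg m_l .
\]
The terms for which equality holds give the matrix of the symbol of $\beta^{p^n}x^{(n)}$ on $\overline N$. By Lemma \ref{lem:gauss}(ii), after a diagonal change of basis the matrix of $[P]_n$ is integral. Its characteristic polynomial then reduces to that of $P^{p^n}$ on $\overline N$ over $\Frac(\gr\Lambda_{T_n})$. The lemma follows.
\end{proof}

\begin{theorem}\label{thm:cycle}
Let $\pi$ satisfy {\rm(H)}. Then $c_k(\pi):=2^{-k}m_\eps(\pi)$, where $k=k(\eps)$, is an integer which depends only on $k$.
\end{theorem}
\begin{proof}
We express $m_\eps(\pi)$ as a sum of $2^k$ spectral multiplicities and show that they are all equal.

\paragraph{Step 1.} Take $w=2$, and put $P_\eps:=\prod_{n=0}^{f-1}y_{n,\eps_n}/(2x_{1,n})$. By Lemma \ref{lem:gauss}(i), $P_\eps$ is adapted to $U_\eps$. The ring $\Frac(S)\otimes_S\overline R$ is a product of copies of $\Frac S$ indexed by the sign sequences, and $P_\eps$ is the idempotent of the factor $\eps$. Filtering $\gr N$ by the powers of $J$, we deduce from Lemmas \ref{lem:compare} and \ref{lem:measure} that, for $n\gg0$,
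\begin{equation}\label{eq:sum}
q^nm_\eps(\pi)=\mu_n(U_\eps)=\sum_{U(\delta,\pm)\subseteq U_\eps}\mu_n(U(\delta,\pm)).
\end{equation}
The sum has $2^k$ terms, each with $k(\delta)=k$. If $k<f$, Corollary \ref{cor:monodromy} shows that they all equal one integer, which depends only on $k$ and $n$. Since $q$ is odd, this proves the theorem for $k<f$.

\paragraph{Step 2.} Suppose that $k=f$, and take $\eps_n=(-1)^n$. Write $U_\eps=U^+\sqcup U^-$ according to the value of $\prod\delta_i$. By \eqref{eq:sum} and Corollary \ref{cor:monodromy}, it remains to prove that $\mu(U^+)=\mu(U^-)$.

Take $w=\frac{p+1}2$. The fraction
\[
\Theta:=\prod_{n=0}^{f-1}x_{3,n}^{p^n}\Big/\Big(x_{1,0}^{(q-1)/2}\prod_{n=0}^{f-1}x_{1,n}^{p^n}\Big)
\]
has weight $0$. The monomial $a_0^{(q-1)/2}$ is a constant times $\prod_nu_n^{q-1}$. So by Lemma \ref{lem:gauss}(i) there is $c\in\F^\times$ such that $\xi(\Theta)$ reduces to $c\prod\delta_i$ for all $\xi\in U_\eps$. Also $|\xi(\Theta)|\le1$ on $\cN$. Hence $P_\eps\cdot(1\pm\Theta/c)/2$ is adapted to $U^\pm$.

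Let $\overline N_\eps$ be the generalised $1$-eigenspace of $P_\eps$ in $\overline N$. By Lemma \ref{lem:compare}, we must show that the generalised eigenspaces of $\Theta$ on $\overline N_\eps$ for $c$ and $-c$ have the same dimension.

The $y_{n,+}y_{n,-}$ act nilpotently on $\gr N$. So $\overline N_\eps$ is the localisation of $\gr N$ at the prime $(y_{n,-\eps_n}\mid n)$ of $\F[y_{n,\pm}]$, and dimension over $\Frac S$ equals length over the local ring at this prime. In this description $H$ acts semilinearly on $\overline N_\eps$ and preserves lengths of submodules.

Up to a nilpotent operator, we may replace $x_{1,n}$ by $y_{n,\eps_n}/2$ in $\Theta$. The resulting fraction is an eigenvector of $H$, with character the inverse of
\[
\alpha^{(q-1)/2+\eps_0+\dots+\eps_{f-1}} .
\]
If $D$ is split, then $f$ is even and this is $\alpha^{(q-1)/2}$. Otherwise $f$ is odd and this is $\alpha^{(q+1)/2}$. In both cases it has order $2$. So some element of $H$ exchanges the two generalised eigenspaces.
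\end{proof}

\subsection{Finite length}
\begin{corollary}\label{cor:length}
Let $\pi$ satisfy {\rm(H)}.
\begin{enumerate}[(i)]
\item We have $\lg^\infty(\pi)\le\sum_kc_k(\pi)$.
\item We have $\sum_\eps m_\eps(\pi)=\sum_k2^{k+1}\binom fk c_k(\pi)$. If $D$ is not split and $\pi$ is infinite-dimensional, this number is at least $4f$.
\end{enumerate}
Here $k$ runs through the even integers in $[0,f]$ if $D$ is split, and through the odd ones otherwise.
\end{corollary}
\begin{proof}
We use the following theorem of Zhao \cite[Cor.~1.2]{Zha2}: an infinite-dimensional admissible representation of $D^\times$ with a central character, whose graded dual is killed by a power of $J$, has Gelfand--Kirillov dimension $f$. So every infinite-dimensional subquotient of $\pi$ has some $m_\eps\ne0$, and then some $c_k\ge1$ by Theorem \ref{thm:cycle}. The $c_k$ are additive, which gives (i).

For (ii), there are $2\binom fk$ sign sequences with $k$ sign changes, and $2^k\binom fk\ge2f$ for $1\le k\le f$.
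\end{proof}

\section{Global results}\label{sec:global}
We now assume that $D$ is not split. Let $\pi$ be a Hecke eigenspace in the global setting of \cite{DL} and \cite[\S5]{Zha1}, under the Taylor--Wiles and genericity assumptions made there. Let $\overline\rho$ be the associated local Galois representation, and $r$ the multiplicity. As in \cite[\S8]{BHHMS1}, we take the local deformation rings away from $v$ to be formally smooth. We use the following known results.
\begin{enumerate}[(a)]
\item (\cite[Thm.~1.1 and \S5]{Zha1}.) For the $\m$-adic filtration, $\gr\pi^\vee\cong\bigoplus_{\chi\in W_D(\overline\rho)}(\overline R/\mathfrak a(\chi))^{\oplus r}$. Here $W_D(\overline\rho)$ is the set of quaternionic weights. For each $n$, the ideal $\mathfrak a(\chi)$ has one generator among $y_{n,+}$, $y_{n,-}$ and $y_{n,+}y_{n,-}$.
\item (\cite[\S\S2.2, 4.2]{Zha1}.) The set $W_D(\overline\rho)$ is a union of at most $2^f$ boxes, each a product of $f$ sets with one or two elements. In a direction with one element the generator is $y_{n,+}y_{n,-}$. In a direction with two elements it takes the values $y_{n,+}$ and $y_{n,-}$ once each.
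\item The representation $\pi$ has Gelfand--Kirillov dimension $f$ \cite{DL}. By miracle flatness \cite[Prop.~A.30]{GN}, used as in \cite[\S8.4]{BHHMS1}, the patched module $M_\infty$ is then flat over the patched ring $R_\infty$. Its special fibre is $\pi^\vee$.
\item (\cite[\S9]{DPS}.) The locally analytic vectors of a non-Eisenstein Hecke eigenspace in the completed cohomology have an infinitesimal character.
\end{enumerate}

\begin{globalthm}\label{thm:global}
The representation $\pi$ satisfies {\rm(H)}, and $c_k(\pi)\le r\cdot2^{f-k}$ for every odd $k\le f$. Consequently
\[
\lg^\infty(\pi)\le r\cdot\lfloor2^{f+1}/3\rfloor .
\]
The same bound holds for the number of infinite-dimensional quotients in any chain of closed subrepresentations of a unitary Banach representation with reduction $\pi$.
\end{globalthm}
\begin{proof}
We may enlarge $\cO$, since extending scalars does not change the $c_k$ and cannot decrease $\lg^\infty$. Choose a homomorphism $R_\infty\to\cO$ coming from a classical eigenform. By (c), $M_\infty\otimes_{R_\infty}\cO$ is $\cO$-flat with special fibre $\pi^\vee$. Its dual is a unit ball in a Hecke eigenspace of completed cohomology. By (d), hypothesis (H) holds.

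By (b), each box contains exactly one $\chi$ with $\mathfrak a(\chi)\subseteq\mathfrak p_\eps$. By (a) we get $m_\eps(\pi)\le r\cdot2^f$, and so $c_k(\pi)\le r\cdot2^{f-k}$. Corollary \ref{cor:length}(i) gives
\[
\lg^\infty(\pi)\le r\sum_{1\le k\le f,\ k\text{ odd}}2^{f-k}=r\cdot\lfloor2^{f+1}/3\rfloor .
\]

For the last assertion, intersect a chain of closed subrepresentations with the unit ball and reduce. This gives a chain in $\pi$ in which infinite-dimensional quotients remain infinite-dimensional.
\end{proof}

\end{document}
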